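\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bl}{{\boldsymbol\ell}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Thr}{Th}

\title{The capacity of the Ising perceptron as a universal bound:\\
majority is least satisfiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
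\maketitle

\begin{abstract}
The Ising perceptron stores $\alpha_\star N+o(N)$ random patterns, where
$\alpha_\star\approx0.833$ is the constant predicted by Krauth and M\'ezard
and established by Ding--Sun, Huang and Shmalo. We show that this constant
solves an extremal problem for sparse random constraint satisfaction. Take
any Boolean predicate that accepts half of its inputs and on which no bounded
set of coordinates has a noticeable effect, for example a balanced predicate
with small influences, or one of large arity with transitive symmetry. Then a
random formula with $0.833N$ such constraints on $N$ variables is satisfiable
with high probability. The constant is optimal, since the threshold of random
$k$-majority formulas tends to $\alpha_\star$ as $k\to\infty$. The same
holds for every acceptance probability, with the perceptron at the
corresponding margin, and the comparison extends to the number of solutions.

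This is an analogue for satisfiability thresholds of the Majority is Stablest
theorem. The proof exchanges half-spaces for constraints one at a time.
Gaussian noise stability shows that a typical exchange does no harm. The main
difficulty is that one sparse constraint can destroy exponentially many
solutions at once. We prove, uniformly in the arity, that any solution set
exposed to such a loss is far more exposed to the pinning of a few random
variables, which the perceptron can afford.
\end{abstract}

\section{Introduction}

Fix a predicate $f:\{-1,1\}^k\to\{0,1\}$ and let $\Sigma=\{-1,1\}^N$. A
\emph{literal} is one of the $2N$ functions $x\mapsto\pm x_i$; we write
$\Omega$ for the set of literals. A tuple $\bl\in\Omega^k$ defines the
constraint
\[
  f_\bl(x)=f(\ell_1(x),\ldots,\ell_k(x))=1 .
\]
A \emph{random $f$-formula} of density $\alpha$ consists of
$M=\lfloor\alpha N\rfloor$ constraints with independent uniform tuples. Its
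threshold $\alpha(f)$ is the supremum of the densities at which it is
satisfiable with high probability, as $N\to\infty$ with $f$ fixed. If $f$
accepts a fraction $p\in(0,1)$ of its inputs, the first moment gives
$\alpha(f)\le\log2/\log(1/p)$. For $p=1/2$ this bound is $1$, and parity
approaches it as $k\to\infty$ \cite{pittel}. We ask how far below it the
threshold can lie.

The answer is given by a dense model. Let $\Psi$ be the standard Gaussian
upper tail, define $\kappa$ by $\Psi(\kappa)=p$, and put
$U_g(x)=\one\{\langle g,x\rangle\ge\kappa\sqrt N\}$. For independent standard
Gaussian vectors $g^a\in\R^N$, the Ising perceptron has the solution set
\[
  S_N^M=\{x\in\Sigma:\ U_{g^a}(x)=1\text{ for all }a\le M\}.
\]
Let $\alpha_\star(p)$ be the supremum of those $\alpha$ for which
$S_N^{\lfloor\alpha N\rfloor}\ne\emptyset$ with high probability. Krauth and
M\'ezard \cite{km} predicted a sharp transition at
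$\alpha_\star=\alpha_\star(1/2)=0.83307\ldots$. Ding and Sun \cite{ds} proved
the lower bound, which holds with high probability by \cite{xu,ns}, and Huang
\cite{huang} proved the upper bound. Each proof assumed a numerical
condition, and Shmalo \cite{shmalo} verified both. A variational formula for
the positive-temperature free energy has since been obtained for general
bounded potentials \cite{openai}.

On the sparse side, thresholds have been located one model at a time, most
notably for $k$-SAT \cite{dss,panchenko26}. For a general predicate there are
weighted second moment bounds \cite{ap,we}, which often give the threshold up
to a constant factor. A diluted perceptron was solved at high temperature in
\cite{mrt}, and noise stability is known to govern the optimum of a random
formula far above its threshold \cite{jmss}. We know of no earlier result
that finds the least threshold in a general class of predicates, or the
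limiting threshold for majority.

Some hypothesis is needed, because $f(y)=\one\{y_1=1\}$ has threshold zero.
We use a one-sided form of resilience, a notion considered for noise
stability in \cite{mossel}. Call $f$ \emph{$(p,\tau)$-resilient} if, after any
set of at most $1/\tau$ coordinates is fixed to any values, it still accepts
at least a fraction $p-\tau$ of the remaining inputs.

\begin{theorem}\label{thm:main}
Fix $p\in(0,1)$.
\begin{enumerate}
\item[(i)] For every $0<\alpha<\alpha_\star(p)$ there is $\tau>0$ such that,
for every $(p,\tau)$-resilient predicate $f$ of any arity, a random
$f$-formula of density $\alpha$ is satisfiable with high probability.
\item[(ii)] For each $\tau>0$, the predicate
$\Thr_k(y)=\one\{y_1+\cdots+y_k\ge\kappa\sqrt k\}$ is $(p,\tau)$-resilient
when $k$ is large. Moreover $\alpha(\Thr_k)\to\alpha_\star(p)$ as
$k\to\infty$.
\end{enumerate}
In particular,
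\[
  \lim_{\tau\downarrow0}\ \inf\{\alpha(f): f\text{ is $(p,\tau)$-resilient}\}
  =\alpha_\star(p).
\]
\end{theorem}

The predicate need not be monotone, symmetric or of low degree, and the
conclusion is that \emph{all} constraints can be satisfied. At $p=1/2$ the
extremal predicate is majority, and the bound is explicit.

\begin{corollary}\label{cor:balanced}
There are absolute constants $\tau_0>0$ and $k_0$ with the following
property. Suppose $f$ accepts half of its inputs, and either all its
influences are at most $\tau_0$, or it has arity at least $k_0$ and is
invariant under a transitive group of coordinate permutations. Then
\[
  0.833\le\alpha(f)\le1 .
\]
For all large odd $k$, a random $k$-majority formula of density $0.8331$ is
unsatisfiable with high probability.
\end{corollary}

\begin{remark}[Status]
The proof of Theorem~\ref{thm:main} uses no computation and no formula for
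$\alpha_\star(p)$. The capacity theorem \cite{ds,ns,huang,shmalo}, which is
computer-assisted, enters only in Corollary~\ref{cor:balanced}.
\end{remark}

We begin with the perceptron and replace its half-spaces by $f$-constraints
one at a time. If $\nu$ is the uniform measure on the solutions of all the
other constraints, then a new constraint $V$ lowers the logarithm of the
number of solutions by the \emph{loss} $-\log\nu(V)$. Three difficulties arise
in comparing the two losses.

First, we know almost nothing about $\nu$. In particular it need not be
replica symmetric. However, $-\log y$ is a power series in $1-y$ with positive
coefficients, and the $n$th moment of $1-\nu(V)$ is the probability that $n$
samples from $\nu$ are all rejected. Neeman's extension \cite{neeman} of
Borell's inequality \cite{borell} says that half-spaces maximize this
probability when the overlaps are nonnegative. Talagrand's positivity
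principle supplies that sign condition, and the invariance method behind
Majority is Stablest \cite{moo,im} passes from Gaussian sets to predicates
(\S\ref{sec:moments}).

Second, moments control only bounded losses, whereas the expected loss of a
sparse constraint is usually infinite. For example, if a positive fraction of
the variables are frozen, then each new constraint removes every solution with
probability bounded away from zero. We show that if $f$ causes a loss above
$t$ with a small probability $\theta$, then pinning about $\theta^{-1/20}$
random variables causes a comparable loss with probability at least $1/2$
(\S\ref{sec:tail}). This estimate is the main new ingredient. It is essential
that its constants do not depend on $k$, and we obtain this by reducing from
$k$ positions to $O(\log(1/\theta))$.

Third, the pinning has to be paid for. A linear number of independent pins
would contradict one another, so we attach to each half-space, with small
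probability, a \emph{choice} between two random lists of pins. These extra
constraints can all be met on a subcube of small codimension, where the
perceptron keeps nearly all its entropy (\S\ref{sec:perceptron},
\S\ref{sec:assembly}). Comparing random constraints through their chance of
destroying a given solution set is a familiar device in threshold proofs; see
for instance \cite{friedgut,am}.

\section{The comparison theorem and its inputs}\label{sec:statements}

Theorem~\ref{thm:main}(i) follows from a statement about the number of
solutions.

\begin{theorem}[Entropy comparison]\label{thm:entropy}
Fix $p\in(0,1)$, $\alpha>0$ and $0<\delta<s$. Suppose that
$|S_N^{\lfloor\alpha N\rfloor}|\ge e^{sN}$ with high probability. Then there
is $\tau>0$ such that, for every $(p,\tau)$-resilient $f$, a random
$f$-formula of density $\alpha$ has at least $e^{\delta N}$ solutions with
high probability.
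\end{theorem}

From now on $p$ is fixed, and all constants may depend on it. They do not
depend on $f$ or $k$ unless we say so. We identify $f$ with its multilinear
extension $f(y)=\sum_S\hat f(S)y^S$ to $[-1,1]^k$. Thus $f(a)$ is the mean of
$f$ under the product measure $\mu_a$ on $\{-1,1\}^k$ with mean vector $a$.
The influences of a multilinear polynomial $Q$ are
$\Inf_j(Q)=\sum_{S\ni j}\hat Q(S)^2$. Literals extend linearly to $[-1,1]^N$,
and $\bl(m)=(\ell_j(m))_j$. The \emph{density} of a set of tuples is its
uniform probability. We write $\nu(V)=\int V\dd\nu$ and
$R(x,x')=\langle x,x'\rangle/N$, so that $\E\,\ell(x)\ell(x')=R(x,x')$ for a
uniform literal $\ell$.

A probability measure $\nu$ on $\Sigma$ is \emph{$\delta$-diffuse} if its
atoms are at most $e^{-\delta N}$. Let $\ent$ be the binary entropy in nats,
and choose $\sigma=\sigma(\delta)\in(0,1/4]$ with $\ent(2\sigma)\le\delta/2$.
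The volume bound for Hamming balls gives
\begin{equation}\label{eq:separated}
  \nu^{\otimes2}\{R>1-\sigma\}\le e^{-\delta N/2}
  \qquad\text{for every $\delta$-diffuse }\nu .
\end{equation}

Besides standard Gaussian and information-theoretic inequalities, we use
three known results.

\emph{Noise stability} \cite[Theorem~1.4]{neeman}. Let $(R_{ii'})$ be an
$n\times n$ positive definite matrix with unit diagonal and nonnegative
entries, and let $G\sim N(0,R)$. Let $X^1,\ldots,X^n$ be centered jointly
Gaussian vectors in $\R^r$ with $\operatorname{Cov}(X^i,X^{i'})=R_{ii'}I_r$.
For measurable $u_i:\R^r\to[0,1]$, define $\kappa_i\in[-\infty,\infty]$ by
$\PP(G_i<\kappa_i)=\E u_i(X^i)$. Then
\begin{equation}\label{eq:neeman}
  \E\prod_{i\le n}u_i(X^i)\le\PP(G_i<\kappa_i\text{ for all }i).
\end{equation}
The cited theorem concerns indicators. To get \eqref{eq:neeman}, apply it to
the sets $\{(x_0,x)\in\R^{1+r}:1-\Psi(x_0)\le u_i(x)\}$ and use Slepian's
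inequality in the extra coordinate.

\emph{Positivity} \cite[Theorem~1 and proof of Corollary~1]{panchenko07}.
Write $\nu_h$ for the probability measure proportional to $e^h\nu$. For each
$\eps>0$ and each $N$ there is a random function $h$ on $\Sigma$, with
$\E\max|h|\le C_\eps\sqrt N$, such that
$\E\nu_h^{\otimes2}\{R\le-\eps\}\le\eps$ for every probability measure $\nu$.
Let $\eps$ tend to zero slowly with $N$, and subtract $\max h$. This gives
random functions $h=h_N\le0$ such that
\begin{equation}\label{eq:positivity}
  \E\max|h|=o(N),\qquad
  \sup_\nu\E\,\nu_h^{\otimes2}\{R<-\xi\}\to0\quad\text{for every }\xi>0 .
\end{equation}

\emph{Hypercontractivity} (see \cite{moo}). If $Q$ is multilinear of degree at
most $d$ in independent variables, each a uniform sign or a standard Gaussian,
then $\|Q\|_3\le2^{d/2}\|Q\|_2$.

\section{The perceptron side}\label{sec:perceptron}

The first two lemmas are variants of estimates of Talagrand
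\cite{talagrand}; see also \cite{ns}. We include the short proofs.

\begin{lemma}[Loss from one half-space]\label{lem:one}
For every $\delta>0$ there are $C,c>0$ such that every $\delta$-diffuse $\nu$
satisfies $\PP(\nu(U_g)<e^{-t})\le Ce^{-ct}$ for $0\le t\le N$.
\end{lemma}
\begin{proof}
After adjusting the constants, it suffices to treat $t_0\le t\le\delta N/8$
for a large constant $t_0$. Sample $n=\lfloor e^t/2\rfloor$ independent points
$x^i$ from $\nu$. If $\nu(U_g)<e^{-t}$, then $U_g$ rejects all of them with
conditional probability at least $1/2$. On the other hand, by
\eqref{eq:separated} all their overlaps are at most $1-\sigma$, except with
probability $n^2e^{-\delta N/2}\le e^{-2t}$. For such points, Sudakov's
inequality gives
$\E\max_i\langle g,x^i\rangle/\sqrt N\ge c_1\sqrt{\sigma t}$. By Gaussian
concentration this maximum is below $\kappa$ with probability at most
$e^{-ct}$.
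\end{proof}

\begin{lemma}[Concentration]\label{lem:conc}
For all $\alpha,\delta,\eps>0$ there is $c>0$ such that, for every
$B\subset\Sigma$ and $M\le\alpha N$, the variable
$Y=\max\{\log|B\cap S_N^M|,\delta N\}$ satisfies
\[
  \PP(|Y-\E Y|\ge\eps N)\le2e^{-cN}.
\]
\end{lemma}
\begin{proof}
Let $\Delta_a\in[0,N]$ be the increase in $Y$ when the $a$th half-space is
deleted. It vanishes unless the other half-spaces leave more than
$e^{\delta N}$ points of $B$. In that case it is at most the loss of $U_{g^a}$
under a $\delta$-diffuse measure. Lemma~\ref{lem:one} therefore gives
$\E[e^{c'\Delta_a}\mid(g^b)_{b\ne a}]\le C'$. With
$\cF_a$ generated by $g^1,\ldots,g^a$, the $a$th martingale difference of $Y$
equals $\E[\Delta_a\mid\cF_{a-1}]-\E[\Delta_a\mid\cF_a]$. By Jensen's
inequality these differences have uniformly bounded conditional exponential
moments, and Bernstein's inequality applies.
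\end{proof}

\begin{lemma}[Robustness of the two phases]\label{lem:robust}
Let $M=\lfloor\alpha N\rfloor$.
\begin{enumerate}
\item[(a)] Suppose $|S_N^M|\ge e^{sN}$ with high probability, and let
$0<s_1<s$. Then there is $\gamma>0$ such that
$\PP(|B\cap S_N^M|\ge e^{s_1N})\to1$, uniformly over subcubes $B$ of
codimension at most $\gamma N$.
\item[(b)] Suppose $\alpha'<\alpha$ and
$\PP(S_N^{\lfloor\alpha'N\rfloor}=\emptyset)$ is bounded away from zero along
a sequence of $N$. Then there is $\eps>0$ such that, with high probability
along that sequence, every $x\in\Sigma$ violates more than $\eps N$ of the $M$
half-space constraints.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Lemma~\ref{lem:conc} with $\delta=s_1$ and $\eps=(s-s_1)/4$, and
take $\gamma\log2<\min\{\eps,c\}$. The subcubes parallel to $B$ partition
$\Sigma$, there are at most $2^{\gamma N}$ of them, and their solution counts
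have the same law. Hence, for large $N$,
\[
  \PP(Y\ge(s-\eps)N)\ge2^{-\gamma N-1}>2e^{-cN}.
\]
This forces $\E Y\ge(s-2\eps)N$. So $Y\ge(s-3\eps)N>s_1N$ with high
probability.

(b) Let $\alpha''=(\alpha+\alpha')/2$ and
$4\delta=(\alpha''-\alpha')\log(1/p)$. At density $\alpha'$, with $B=\Sigma$,
the variable $Y$ equals $\delta N$ with probability bounded below. Hence
$\E Y\le2\delta N$ and $\PP(Y\ge3\delta N)\le2e^{-cN}$. A first moment bound
over the next constraints gives
\[
  \PP\bigl(S_N^{\lfloor\alpha''N\rfloor}\ne\emptyset\bigr)
  \le2e^{-cN}+e^{3\delta N}p^{(\alpha''-\alpha')N-1}\le e^{-c'N}.
\]
For $\eps<\alpha-\alpha''$, the probability that some point violates at most
$\eps N$ constraints is thus at most $\binom M{\lfloor\eps N\rfloor}e^{-c'N}$.
This tends to zero when $\eps$ is small.
\end{proof}

\section{The moment comparison}\label{sec:moments}

The next lemma adapts the proof of Majority is Stablest \cite{moo,im} to
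replicas drawn from an arbitrary measure. Its second step is a standard
regularity argument; compare \cite{jones,mossel}.

\begin{lemma}[Half-spaces reject most often]\label{lem:moments}
For all $\sigma\in(0,1/2]$, $n\ge1$ and $\eps>0$ there are $\xi,\tau>0$ with
the following property. If $f$ is $(p,\tau)$-resilient and $\nu$ is a
probability measure on $\Sigma$ satisfying
\begin{equation}\label{eq:good}
  \nu^{\otimes2}\{R\notin[-\xi,1-\sigma]\}\le\xi,
\end{equation}
then $\E(1-\nu(f_\bl))^n\le\E(1-\nu(U_g))^n+\eps$.
\end{lemma}
\begin{proof}
We choose $\rho<1$ close to $1$, then a large integer $d$, and then small
$\xi$, $\eta$ and $\tau$, in this order. An error is called \emph{small} if
these choices make it less than any prescribed fraction of $\eps$, uniformly
in $f$, $N$ and $\nu$.

\emph{Smoothing.} For $J\subset[k]$ put
$f^J(y)=\sum_S\hat f(S)\rho^{|S\setminus J|}y^S$. This function takes values
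in $[0,1]$ on the cube. The literals are independent and have symmetric signs,
so
\[
\begin{aligned}
  \E\bigl(\nu(f_\bl)-\nu(f^J_\bl)\bigr)^2
  &=\sum_S\hat f(S)^2(1-\rho^{|S\setminus J|})^2\int R^{|S|}\dd\nu^{\otimes2}\\
  &\le\xi+\sup_{j\ge0}(1-\rho^j)^2(1-\sigma)^j .
\end{aligned}
\]
The supremum tends to zero as $\rho\uparrow1$. Replacing $f$ by $f^J$
therefore causes a small error, whatever $J$ is.

\emph{Choice of $J$.} For $a\in\{-1,1\}^J$ let $f_a$ and $f^J_a$ be the
restrictions of $f$ and $f^J$. Call $a$ regular if all influences of $f^J_a$
are at most $\eta$. For $J'\supset J$,
\[
  \|f^{J'}\|_2^2=\E_a\sum_{S\subset J^c}\hat f_a(S)^2\rho^{2|S\setminus J'|}.
\]
If more than a fraction $\eta$ of the $a$ are irregular, add to $J$ one
influential coordinate for each of them. This raises $\|f^J\|_2^2$ by at least
$\eta^2(\rho^{-2}-1)$. Since $\|f^J\|_2^2\le1$, the process started from
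$J=\emptyset$ stops with $|J|$ bounded in terms of $\rho$ and $\eta$. We may
thus assume $|J|\le1/\tau$, and then $\E f^J_a=\E f_a\ge p-\tau$ for every
$a$.

\emph{Invariance.} Write both moments as integrals over $x^1,\ldots,x^n$
drawn from $\nu$. At a cost of $n^2\xi$ we may assume that all
$R_{ii'}=R(x^i,x^{i'})$ are at least $-\xi$. For such fixed points we must
show, up to a small error, that
\begin{equation}\label{eq:goal}
  \E\prod_i\bigl(1-f^J_\bl(x^i)\bigr)\le\PP(G_i<\kappa\text{ for all }i),
  \qquad G\sim N(0,R).
\end{equation}
Condition on the literals in $J$. Each $a^i=(\ell_j(x^i))_{j\in J}$ is
uniform, so all of them are regular except with probability $n\eta$. Assume
that they are. Let $Q_i$ be the part of $f^J_{a^i}$ of degree at most $d$, let
$Y^i=(\ell_j(x^i))_{j\notin J}$, and write $[u]$ for the point of $[0,1]$
nearest to $u$. Then $\|f^J_{a^i}-[Q_i]\|_2\le\rho^d$, so we may replace
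$f^J_{a^i}(Y^i)$ by $[Q_i(Y^i)]$.

The vectors $(Y^i_j)_{i\le n}$, for $j\notin J$, are independent and centered
with covariance $R$. Replace them one at a time by Gaussian vectors
$(X^i_j)_{i\le n}$ with the same covariance. For $\Theta:\R^n\to\R$ with
bounded third derivatives, the Taylor terms of order at most two cancel in
each replacement. Hypercontractivity, applied to each $i$ separately, bounds
the remainders, and we get
\[
  \bigl|\E\Theta\bigl((Q_i(Y^i))_i\bigr)-\E\Theta\bigl((Q_i(X^i))_i\bigr)\bigr|
  \le C_{\Theta,d}\sum_{i,j}\Inf_j(Q_i)^{3/2}
  \le C_{\Theta,d}\,nd\sqrt\eta .
\]
Lipschitz functions are uniform limits of such $\Theta$. Hence the left side
of \eqref{eq:goal} may be replaced by $\E\prod_i(1-[Q_i(X^i)])$. For the same
reason, $p_i=\E[Q_i(X^i)]$ is at least $p$ up to a small error; here the
square brackets again denote truncation.

\emph{Noise stability.} With independent standard Gaussian vectors
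$V^0,\ldots,V^n$, put
\[
  \tilde X^i=\frac{X^i+\sqrt\xi\,V^0+\sqrt\xi\,V^i}{\sqrt{1+2\xi}},
\]
and define $\tilde G$ from $G$ in the same way. The new correlation matrix is
positive definite and has nonnegative entries. Also
$\|Q_i(X^i)-Q_i(\tilde X^i)\|_2^2\le2d\xi$, which is small. By
\eqref{eq:neeman}, with $\Psi(\kappa_i)=p_i$,
\[
\begin{aligned}
  \E\prod_i\bigl(1-[Q_i(\tilde X^i)]\bigr)
  &\le\PP(\tilde G_i<\kappa_i\text{ for all }i)\\
  &\le\PP(G_i<\kappa\text{ for all }i)
    +\sum_i\Bigl((p-p_i)_++\PP(\tilde G_i<\kappa\le G_i)\Bigr).
\end{aligned}
\]
The last sum is small, which proves \eqref{eq:goal}.
\end{proof}

Let $\pi_\sigma$ be the symmetric law on $\{-1,0,1\}$ with mass $\sigma$ at
zero. One consequence of Lemma~\ref{lem:moments} is a form of the ``It Ain't
Over Till It's Over'' theorem of \cite{moo}.

\begin{lemma}[Random restrictions]\label{lem:restrict}
For all $\sigma\in(0,1/2]$ and $\eps>0$ there are $\eta,\tau>0$ such that
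every $(p,\tau)$-resilient $f$ satisfies $\PP(f(z)\le\eta)\le\eps$ for
$z\sim\pi_\sigma^{\otimes k}$.
\end{lemma}
\begin{proof}
Let $\Gamma_n$ be the probability that $n$ standard Gaussians with pairwise
correlation $1-\sigma$ are all below $\kappa$. Then $\Gamma_n\to0$; fix $n$
with $\Gamma_n\le\eps/4$. Let $\nu$ be uniform on a subcube with
$\lfloor\sigma N\rfloor$ free coordinates. As $N\to\infty$ its overlaps
concentrate at $1-\sigma$, and $\nu(f_\bl)$ converges in law to $f(z)$.
Lemma~\ref{lem:moments}, with parameters $\sigma/2$, $n$ and $\eps/4$, gives
$\E(1-f(z))^n\le\eps/2$. Take $\eta=1/(2n)$, so that $(1-\eta)^n\ge1/2$.
\end{proof}

\section{The tail of the loss}\label{sec:tail}

No positivity of overlaps is assumed in this section. Fix $\delta>0$, let
$\sigma=\sigma(\delta)$ be as in \S\ref{sec:statements}, and put
\[
  \cM=\Bigl\{m\in[-1,1]^N:\ \frac1N\sum_i(1-|m_i|)\ge4\sigma\Bigr\}.
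\]
Seen through $k$ random literals, a diffuse measure looks like a mixture of
product measures with means in $\cM$. The proof is the pinning argument of
\cite{montanari,rt}.

\begin{lemma}[Product decomposition]\label{lem:product}
For each $k$ there is a sequence $\eps_N\to0$ with the following property,
for large $N$. For every $\delta$-diffuse $\nu$ there is a probability measure
$\Pi$ on $\cM$ such that $\E_\bl\Delta(\bl)\le\eps_N$. Here $\Delta(\bl)$ is
the total variation distance between $\int\mu_{\bl(m)}\dd\Pi(m)$ and the law
of $\bl(x)$ under $x\sim\nu$.
\end{lemma}
\begin{proof}
Let $i_1,i_2,\ldots$ be independent uniform indices. Let $e_t$ be the
conditional entropy of $x_{i_{t+1}}$ given $x_{i_1},\ldots,x_{i_t}$, averaged
over the indices. This sequence is nonincreasing and lies in $[0,\log2]$.
Given $x_{i_1},\ldots,x_{i_t}$, consider the relative entropy of the law of
$(x_{i_{t+1}},\ldots,x_{i_{t+k}})$ with respect to the product of its
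marginals. Its mean is
\[
  \sum_{j=0}^{k-1}(e_t-e_{t+j})\le k(e_t-e_{t+k}).
\]
The right side sums over $t$ to at most $k^2\log2$. We can therefore fix
$t\le\sqrt N$ and $i_1,\ldots,i_t$ so that the mean is at most
$k^2/\sqrt N$.

These coordinates cut $\Sigma$ into at most $2^{\sqrt N}$ cells. Let $m$ be
the conditional mean of $x$ in its cell. By Pinsker's inequality, the distance
between $\mu_{\bl(m)}$ and the conditional law of $\bl(x)$ is at most
$kN^{-1/4}$ on average. The cells of mass below $e^{-\delta N/2}$ have total
mass $o(1)$, and we discard them. On each remaining cell the conditional
entropy is at least $\delta N/2$. By subadditivity and concavity,
\[
  \ent(2\sigma)\le\frac\delta2\le\ent\Bigl(\frac1{2N}\sum_i(1-|m_i|)\Bigr),
\]
so $m\in\cM$. Let $\Pi$ be the law of $m$ given that its cell remains.
\end{proof}

We shall twice use the following \emph{rounding}. Let $w\in[-1,1]$ be random,
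with $\E w=0$ and $\E(1-|w|)\ge\sigma$. Given $w$, put $z=0$ with probability
$\sigma(1-|w|)/\E(1-|w|)$. This is at most $1-|w|$, so the remaining mass can
be divided between $\pm1$ in such a way that $\E[z\mid w]=w$. The resulting
$z$ has law $\pi_\sigma$.

\begin{lemma}[Tightness of the loss]\label{lem:tight}
For every $\theta>0$ there are $K,\tau>0$ such that, if $f$ is
$(p,\tau)$-resilient, $N$ is large in terms of $k$, and $\nu$ is
$\delta$-diffuse, then $\PP(\nu(f_\bl)<e^{-K})\le\theta$.
\end{lemma}
\begin{proof}
Take $\eta,\tau$ from Lemma~\ref{lem:restrict} with $\eps=\theta/8$. For
$m\in\cM$, rounding each $\ell_j(m)$ independently gives
$z\sim\pi_\sigma^{\otimes k}$ with $\E[f(z)\mid\bl]=f(\bl(m))$. If this
conditional mean is at most $\eta/2$, then $f(z)\le\eta$ with conditional
probability at least $1/2$. Hence $\PP(f(\bl(m))\le\eta/2)\le\theta/4$. The
same use of Markov's inequality over $m\sim\Pi$ gives
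\[
  \PP\Bigl(\int f(\bl(m))\dd\Pi(m)\le\eta/4\Bigr)\le\theta/2 .
\]
The integral is within $\Delta(\bl)$ of $\nu(f_\bl)$, and
$\PP(\Delta(\bl)>\eta/8)\to0$. Take $K=\log(8/\eta)$.
\end{proof}

Tightness is not enough, since a linear number of constraints will be added.
We have to understand a set $E$ of harmful tuples whose density $\theta$ is
arbitrarily small. The next lemma fixes all but $O(\log(1/\theta))$ of the
literals, while keeping both $E$ and $f$ polynomially large in $\theta$. For
$H\subset[k]$ and $\lambda\in\Omega^{[k]\setminus H}$, let
$E_\lambda\subset\Omega^H$ be the corresponding section of $E$. For
$T\subset H$, the three arguments of $f(\cdot,\cdot,\cdot)$ refer to the
positions in $[k]\setminus H$, in $T$, and in $H\setminus T$.

\begin{lemma}[Reduction to few positions]\label{lem:tree}
There are $C\ge1$ and $\tau>0$ with the following property. Let $f$ be
$(p,\tau)$-resilient, let $E\subset\Omega^k$ have density
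$\theta\in(0,1/2]$, and let $\Pi$ be a probability measure on $\cM$. Then
there are $H\subset[k]$ and $\lambda\in\Omega^{[k]\setminus H}$ such that
$|H|\le C\log(1/\theta)$, the section $E_\lambda$ has density at least
$\theta/10$, and
\begin{equation}\label{eq:alive}
  \int f(\lambda(m),\lambda'(m),0)\dd\Pi(m)\ge\theta^C
\end{equation}
for every $T\subset H$ with $|T|\le80$ and every $\lambda'\in\Omega^T$.
\end{lemma}
\begin{proof}
\emph{A decision tree.} Draw $\bl$ uniformly from $E$, and visit the positions
$j=1,\ldots,k$ in order. Let $\cF_{j-1}$ be generated by the literals revealed
before step $j$. Let $q_j$ be the law of $\ell_j$ given $\cF_{j-1}$, and let
$I_j$ be its relative entropy with respect to the uniform law. If
$I_j>\sigma^2/2$, put $j$ into $H$ and leave $\ell_j$ unrevealed. Otherwise
reveal $\lambda_j=\ell_j$. We call the outcome $(H,\lambda)$ a leaf.

Since $\cF_{j-1}$ is determined by $\ell_1,\ldots,\ell_{j-1}$, convexity and
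the chain rule for relative entropy give $\E\sum_jI_j\le\log(1/\theta)$. So
with probability at least $9/10$,
\begin{equation}\label{eq:budget}
  \sum_jI_j\le10\log(1/\theta),\qquad\text{and hence}\qquad
  |H|\le20\sigma^{-2}\log(1/\theta).
\end{equation}
Different leaves define disjoint cylinders in $\Omega^k$. Those in which $E$
has relative density below $\theta/10$ contain at most a tenth of $E$. Thus,
with probability at least $9/10$, the section $E_\lambda$ has density at least
$\theta/10$.

\emph{Removing the bias.} Fix $m\in\cM$; the tree does not depend on $m$. At a
revealed position put $a_j=\ell_j(m)$, and write $\E_j$ for expectation under
$q_j$. Pinsker's inequality gives
\[
  |\E_ja_j|\le\sqrt{2I_j},\qquad
  \E_j(1-|a_j|)\ge4\sigma-\sqrt{I_j/2}\ge2\sigma .
\]
Define
\[
  c_j=\frac{\E_ja_j}{\E_j(1-|a_j|)},\qquad w_j=a_j-c_j(1-|a_j|).
\]
Then $c_j^2\le I_j/(2\sigma^2)\le1/4$, so $1-|w_j|\ge(1-|a_j|)/2$. It follows
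that $\E_jw_j=0$ and $\E_j(1-|w_j|)\ge\sigma$.

Using fresh randomness, round $w_j$ to $z_j$ under the conditional law $q_j$.
At a position $j\in H$, draw $z_j\sim\pi_\sigma$ afresh. In both cases $z_j$
has law $\pi_\sigma$ given $\cF_{j-1}$ and $z_1,\ldots,z_{j-1}$. Hence
$z\sim\pi_\sigma^{\otimes k}$ exactly, although $\bl$ was drawn from the rare
set $E$. Given the leaf, the $z_j$ are independent, with means $w_j$ outside
$H$ and law $\pi_\sigma$ on $H$.

Take $\eta,\tau$ from Lemma~\ref{lem:restrict} with $\eps=4^{-80}/20$. Call a
leaf \emph{bad for $m$} if $f(w,v,0)<\eta/2$ for some $T\subset H$ with
$|T|\le80$ and some $v\in\{-1,1\}^T$. Given such a leaf, $z_T=v$ has
probability at least $4^{-80}$. Given this as well, $f(z)\le\eta$ has
probability at least $1/2$. The probability of a bad leaf is therefore at most
$2\cdot4^{80}\eps=1/10$.

\emph{Undoing the correction.} If $|a_j|=1$ then $w_j=a_j$, and otherwise
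$(w_j-a_j)^2/(1-a_j^2)\le c_j^2$. Hence the density of $\mu_w$ with respect to
$\mu_a$ has second moment at most $\prod_j(1+c_j^2)$. Consider a leaf that
satisfies \eqref{eq:budget} and is not bad for $m$. For all $T$ and $v$ as
above, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
  f(\lambda(m),v,0)\ge f(w,v,0)^2\,e^{-\sum_jc_j^2}
  \ge(\eta/2)^2\,\theta^{5/\sigma^2}.
\end{equation}
By multilinearity the final lower bound also holds for $v\in[-1,1]^T$.

For each $m$, the three favorable events hold together with probability at
least $7/10$. Averaging over $\Pi$, we find a leaf that satisfies
\eqref{eq:budget} and the section bound, and is not bad for a set of $m$ of
$\Pi$-measure at least $7/10$. Integrating \eqref{eq:cs} gives
\eqref{eq:alive} for a suitable $C$, because $\theta\le1/2$.
\end{proof}

We now prove the main estimate. A list $P\in\Omega^L$ is identified with the
event that all its literals equal $1$. The second half of the proof passes to
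a spread section and covers it by random sampling, as in the sunflower
argument of \cite{alwz}.

\begin{lemma}[Pinning detects large losses]\label{lem:pin}
There are $\theta_0,\tau>0$ such that the following holds for every
$(p,\tau)$-resilient $f$, when $N$ is large in terms of $k$. Let $t\ge0$, and
let $\nu$ be a probability measure on $\Sigma$ with atoms at most
$e^{-t-\delta N}$. Suppose that
\[
  \theta:=\PP\bigl(\nu(f_\bl)<e^{-t}\bigr)\in(0,\theta_0].
\]
Then for every integer $L\ge\theta^{-1/20}$, a uniform $P\in\Omega^L$
satisfies
\[
  \PP\bigl(\nu(P)<e^{-t+L/2}\bigr)\ge\tfrac12 .
\]
\end{lemma}
\begin{proof}
Let $E=\{\bl:\nu(f_\bl)<e^{-t}\}$, and suppose instead that
$\cG=\{P:\nu(P)\ge e^{-t+L/2}\}$ has density above $1/2$. For $P\in\cG$ the
measure $\nu_P=\nu(\,\cdot\mid P)$ is $\delta$-diffuse, and
\begin{equation}\label{eq:contra}
  \nu_P(f_\bl)<e^{-L/2}\qquad(P\in\cG,\ \bl\in E).
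\end{equation}
Let $\bar\nu$ be the average of $\nu_P$ over $P\in\cG$. It too is
$\delta$-diffuse. We shall contradict \eqref{eq:contra}. Let $C_1=3C$, with
$C$ from Lemma~\ref{lem:tree}.

\emph{Few positions.} We claim that there are $E^0\subset E$, a set $H$ with
$|H|\le C_1\log(1/\theta)$, and $\lambda\in\Omega^{[k]\setminus H}$ with two
properties. The section $E^0_\lambda$ has density at least $\theta^2$, and
\begin{equation}\label{eq:alive2}
  \int f(\lambda(x),\lambda'(x),0)\dd\bar\nu(x)\ge\theta^{C_1}
\end{equation}
whenever $T\subset H$, $|T|\le80$, $\lambda'\in\Omega^T$, and
$(\lambda,\lambda')$ extends to a member of $E^0$.

If $k\le\log(1/\theta)$, take $E^0=E$ and $H=[k]$. By resilience the integrand
in \eqref{eq:alive2} is at least $p-\tau$, which suffices when $\tau$ and
$\theta_0$ are small.

Otherwise $\theta>e^{-k}$. Apply Lemma~\ref{lem:product} to $\bar\nu$, and let
$E^0=\{\bl\in E:\Delta(\bl)\le\sqrt{\eps_N}\}$. For $N$ large in terms of $k$,
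its density lies in $[\theta/2,\theta]$. Apply Lemma~\ref{lem:tree} to $E^0$
and $\Pi$. Then $|H|\le C\log(2/\theta)$, and the section has density at least
$\theta/20\ge\theta^2$. If $\bl\in E^0$ extends $(\lambda,\lambda')$, the
integrand in \eqref{eq:alive2} is a $[0,1]$-valued function of $\bl(x)$. The
integral is therefore at least $(\theta/2)^C-\sqrt{\eps_N}\ge\theta^{C_1}$,
again because $\theta>e^{-k}$. This proves the claim.

\emph{A spread section.} Let $A=\theta^{-1/40}$. Choose $T\subset H$ and
$\lambda'\in\Omega^T$ to maximize $A^{-|T|}$ times the density of the section
$E'=E^0_{\lambda,\lambda'}\subset\Omega^{H'}$, where $H'=H\setminus T$. The
maximum is at least $\theta^2$. Hence $|T|\le80$, and $E'$ has density
$\beta>0$. By maximality,
\begin{equation}\label{eq:spread}
  \text{fixing any $r$ further positions leaves a section of density at most }
  A^r\beta .
\end{equation}
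For $u\in\{-1,1\}^{H'}$ put $F_u(x)=f(\lambda(x),\lambda'(x),u)$. The
integrand in \eqref{eq:alive2} is the average of the $F_u$, so we can fix $u$
with $\bar\nu(F_u)\ge\theta^{C_1}$. Consequently
\begin{equation}\label{eq:Gprime}
  \cG'=\{P\in\cG:\nu_P(F_u)\ge\theta^{C_1}/2\}
  \quad\text{has density at least }\theta^{C_1}/4 .
\end{equation}

\emph{Covering.} Say that $P$ \emph{covers} if there is $\lambda''\in E'$ such
that each literal $u_j\lambda''_j$, $j\in H'$, occurs in $P$. If $H'$ is
empty, every $P$ covers. Otherwise put $b=\lceil C_1\log(1/\theta)\rceil$ and
$n=\lceil Ab\rceil$. Within a block of $bn$ entries of $P$, allot $n$ entries
$P_{j,1},\ldots,P_{j,n}$ to each $j\in H'$. Let $X$ count the choices
$(i_j)\in[n]^{H'}$ with $(u_jP_{j,i_j})_{j\in H'}\in E'$. Then
$\E X=n^{|H'|}\beta$. By \eqref{eq:spread}, two choices that agree in exactly
$r$ positions both succeed with probability at most $A^r\beta^2$. Therefore
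\[
  \frac{\E X^2}{(\E X)^2}\le\Bigl(1+\frac An\Bigr)^{|H'|}\le e,
  \qquad\text{so}\qquad\PP(X>0)\ge\frac1e .
\]
When $\theta_0$ is small, $P$ contains
$\lfloor L/(bn)\rfloor\ge\theta^{-1/50}$ disjoint blocks. It then fails to
cover with probability at most $(1-1/e)^{\theta^{-1/50}}<\theta^{C_1}/4$.

By \eqref{eq:Gprime}, some $P\in\cG'$ covers. Let
$\bl=(\lambda,\lambda',\lambda'')\in E$ be the resulting tuple. On the support
of $\nu_P$ we have $\lambda''(x)=u$. Thus, for small $\theta_0$,
\[
  \nu_P(f_\bl)=\nu_P(F_u)\ge\theta^{C_1}/2
  \ge\exp(-\theta^{-1/20}/2)\ge e^{-L/2},
\]
contrary to \eqref{eq:contra}. The conditions imposed on $\theta_0$ involve
only $p$ and $C_1$.
\end{proof}

\section{Assembly}\label{sec:assembly}

We first construct the constraints that pay for large losses. Given an integer
$n_0\ge2$, let $L$ be a nonnegative random integer with
\[
  \PP(L\ge n)=\max\{n,n_0\}^{-10}\qquad(n\ge1).
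\]
Given $L$, draw independent uniform lists $P,P'\in\Omega^L$, and let $D$ be
the indicator of the event $P\cup P'$. Thus $D\equiv1$ when $L=0$. Let
$(L_a,D_a)$, for $a\le M=\lfloor\alpha N\rfloor$, be independent copies.

\begin{lemma}[The extra constraints are cheap]\label{lem:extra}
Fix $\alpha,\gamma>0$ and take $n_0$ large. With high probability,
$\sum_aL_a\le\gamma N$ and all the $D_a$ equal $1$ on some subcube of
codimension at most $\gamma N$.
\end{lemma}
\begin{proof}
We have $\E L^2\to0$ as $n_0\to\infty$. By the law of large numbers and a
union bound, with high probability
\[
  \sum_aL_a\le\gamma N,\qquad\sum_a(2L_a)^2\le N/4,\qquad
  \max_a2L_a\le N^{1/5}.
\]
Condition on such lengths. Form the bipartite multigraph with an edge from
constraint $a$ to the variable of each of its $2L_a$ literals. A component
with more edges than vertices contains a path together with two further edges
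whose ends lie on that path. The expected number of paths through $r$
constraints is at most $4N\cdot4^{-r}$. Given such a path, two further edges
are present with probability at most $(rN^{1/5}(r+1)/N)^2$. The sum over $r$
is $O(N^{-3/5})$. So with high probability each component has at most one
cycle.

The edges can then be oriented so that every vertex has in-degree at most one.
Each constraint has at most one incoming edge, so all edges of one of its two
lists point to variables. Select that list. No variable occurs twice among the
selected literals, so we can make them all equal to $1$ by fixing
$\sum_aL_a$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
\emph{The interpolation.} Choose $\delta<s_2<s_1<s$. Take $\gamma$ from
Lemma~\ref{lem:robust}(a), decrease it if necessary, and choose $\eps>0$ so
that $\gamma+\alpha\eps<s_1-s_2$. Take $n_0$ from Lemma~\ref{lem:extra}. With
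$g$ independent of $(L,D)$, define the reference factor
\[
  W(x)=e^{-\eps-L}\,U_g(x)\,D(x)\in[0,1].
\]
Let $W_a$ be copies of $W$, let $\bl^a$ be uniform tuples, and let $h\le0$ be
as in \eqref{eq:positivity}, all independent. For $0\le j\le M$ put
\[
  Z_j=\sum_{x\in\Sigma}e^{h(x)}\prod_{a\le j}f_{\bl^a}(x)\prod_{a>j}W_a(x).
\]
The $f$-formula has at least $Z_M$ solutions. At the other end, the subcube
$B$ of Lemma~\ref{lem:extra} is independent of the Gaussian vectors. So with
high probability
\[
  \log Z_0\ge\log|B\cap S_N^M|-\eps M-\sum_aL_a-\max|h|\ge s_2N .
\]
Fix a smooth nondecreasing function $\chi$ that equals $0$ on
$[-\infty,\delta]$ and $1$ on $[s_2,\infty)$. Then
$\E\chi(N^{-1}\log Z_0)\to1$. It suffices to show, uniformly in $j$, that
\begin{equation}\label{eq:step}
  \E\chi(N^{-1}\log Z_{j-1})-\E\chi(N^{-1}\log Z_j)\le o(1/N).
\end{equation}
Indeed, summing gives $\E\chi(N^{-1}\log Z_M)\to1$, and so
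$Z_M>e^{\delta N}$ with high probability.

\emph{The constants.} With $\theta_0$ from Lemma~\ref{lem:pin}, let
$\theta_1=\min\{\theta_0,n_0^{-20},2^{-24}\}$. Choose $K>\eps$ so large that
Lemma~\ref{lem:tight} holds for $\theta_1$, and that the constants of
Lemma~\ref{lem:one} satisfy $\int_{K-\eps}^\infty Ce^{-ct}\dd t\le\eps/3$.
Put $\phi_n(y)=\sum_{i=1}^n(1-y)^i/i$, and choose $n$ with
$\phi_n(e^{-K})\ge K-\eps/3$. Then
\begin{equation}\label{eq:phi}
  \min\{-\log y,K\}-\eps/3\le\phi_n(y)\le\min\{-\log y,n\}
  \qquad(0\le y\le1).
\end{equation}
By Lemma~\ref{lem:moments} with $\sigma=\sigma(\delta)$, we can choose $\xi$
and $\tau$ so that \eqref{eq:good} implies
\begin{equation}\label{eq:phicomp}
  \E\phi_n(\nu(f_\bl))\le\E\phi_n(\nu(U_g))+\eps/3 .
\end{equation}
Decrease $\tau$ so that Lemmas~\ref{lem:tight} and~\ref{lem:pin} apply. None
of these choices depends on $f$. Now fix a $(p,\tau)$-resilient $f$ and let
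$N$ be large.

\emph{One exchange.} Condition on $h$ and on all factors except the $j$th. Let
$e^{uN}$ be the sum with that factor omitted. If $u\le\delta$, both terms of
\eqref{eq:step} vanish conditionally. Otherwise let $\nu$ be the corresponding
normalized measure. Each summand is at most $1$, so the atoms of $\nu$ are at
most $e^{-uN}$. Let $\Lambda_f,\Lambda_U,\Lambda_W\in[0,\infty]$ be the losses
of $f_\bl$, $U_g$ and $W$ under $\nu$. The conditional value of the left side
of \eqref{eq:step} is
\begin{equation}\label{eq:layer}
  \frac1N\int_0^{(u-\delta)N}\chi'(u-t/N)
  \bigl[\PP(\Lambda_f>t)-\PP(\Lambda_W>t)\bigr]\dd t .
\end{equation}

\emph{Large losses.} Let $K\le t\le(u-\delta)N$ and
$\theta=\PP(\Lambda_f>t)$. Lemma~\ref{lem:tight} gives $\theta\le\theta_1$.
Suppose $\theta>0$. The atoms of $\nu$ are at most $e^{-t-\delta N}$, so
Lemma~\ref{lem:pin} applies. Given any $L\ge\theta^{-1/20}$, both $\nu(P)$ and
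$\nu(P')$ are below $e^{-t+L/2}$ with probability at least $1/4$. In that case
$\nu(W)<2e^{-t-L/2}\le e^{-t}$. Since $\theta^{-1/20}\ge n_0$,
\[
  \PP(\Lambda_W>t)\ge\tfrac14\,(2\theta^{-1/20})^{-10}
  =2^{-12}\sqrt\theta\ge\theta .
\]
The integrand of \eqref{eq:layer} is therefore nonpositive for $t\ge K$.

\emph{Bounded losses.} The weight $\chi'(u-t/N)$ vanishes for
$t>(u-\delta)N$, and on $[0,K]$ it differs from $\chi'(u)$ by at most
$K\|\chi''\|_\infty/N$. Hence \eqref{eq:layer} is at most
\begin{equation}\label{eq:bounded}
  \frac{\chi'(u)}N\bigl(\E\min\{\Lambda_f,K\}-\E\min\{\Lambda_W,K\}\bigr)
  +\frac{K^2\|\chi''\|_\infty}{N^2}.
\end{equation}
If $\nu$ satisfies \eqref{eq:good}, then \eqref{eq:phi}, \eqref{eq:phicomp}
and Lemma~\ref{lem:one} give
\[
  \E\min\{\Lambda_f,K\}\le\E\min\{\Lambda_U,n\}+\frac{2\eps}3
  \le\E\min\{\Lambda_U,K-\eps\}+\eps\le\E\min\{\Lambda_W,K\}.
\]
The last step uses $\Lambda_W\ge\Lambda_U+\eps$. So the first term of
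\eqref{eq:bounded} is nonpositive under \eqref{eq:good}, and it is at most
$K\|\chi'\|_\infty/N$ in any case.

Finally, $\nu$ is the tilt by $e^h$ of a measure independent of $h$. By
\eqref{eq:separated}, \eqref{eq:positivity} and Markov's inequality, the
probability that $u>\delta$ and \eqref{eq:good} fails tends to zero, uniformly
in $j$. Averaging \eqref{eq:bounded} proves \eqref{eq:step}.
\end{proof}

It remains to deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:balanced}.

\emph{Lower bound.} Let $\alpha<\alpha'<\alpha_\star(p)$ and
$0<s<(\alpha'-\alpha)\log(1/p)$. A first moment bound gives
\[
  \PP\bigl(S_N^{\lfloor\alpha'N\rfloor}\ne\emptyset\bigr)
  \le\PP\bigl(|S_N^{\lfloor\alpha N\rfloor}|\ge e^{sN}\bigr)
  +e^{sN}p^{(\alpha'-\alpha)N-1}.
\]
The left side tends to $1$ and the last term to $0$. Thus
Theorem~\ref{thm:entropy} applies with $\delta=s/2$, which proves part~(i).
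Fixing boundedly many inputs moves the sum in $\Thr_k$ by $o(\sqrt k)$, so the
central limit theorem shows that $\Thr_k$ is $(p,\tau)$-resilient for large
$k$. Hence $\liminf_k\alpha(\Thr_k)\ge\alpha_\star(p)$.

\emph{Upper bound.} Let $\alpha>\alpha_\star(p)$. At this density, let $V_k$
and $V_\infty$ be the least numbers of violated constraints in the
$\Thr_k$-formula and in the perceptron. By Lemma~\ref{lem:robust}(b), there is
$\eps>0$ such that $\E V_\infty\ge\eps N$ along a sequence of $N$. For
$\beta>0$ let
\[
  Z^\beta=\sum_{x\in\Sigma}
  \exp\bigl(-\beta\,\#\{\text{constraints violated by }x\}\bigr).
\]
Adding a constraint with indicator $F$ changes $\log Z^\beta$ by
\[
  -\sum_{n\ge1}\frac{(1-e^{-\beta})^n}n\,(1-\nu(F))^n,
\]
where $\nu$ is the current Gibbs measure.

Fix $n$ points of $\Sigma$. Their normalized sums of $k$ random literals have
the same covariance matrix as their Gaussian fields
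$\langle g,x^i\rangle/\sqrt N$. The summands are independent and bounded, and
the Gaussian marginals are standard. Lindeberg's method, applied to smooth
approximations of an orthant, shows that the two probabilities of rejecting
all $n$ points differ by $o_k(1)$. This holds uniformly in $N$ and in the
points. The coefficients in the series are summable. So exchanging all $M$
constraints changes $\E\log Z^\beta$ by at most $r_k(\beta)M$, where
$r_k(\beta)\to0$ as $k\to\infty$.

In either model, with $V$ the least number of violations,
$0\le\log Z^\beta+\beta V\le N\log2$. Therefore
\[
  |\E V_k-\E V_\infty|\le\frac{N\log2+r_k(\beta)M}\beta .
\]
Taking $\beta$ and then $k$ large gives $\E V_k\ge\eps N/2$ along the
sequence. Changing one constraint changes $V_k$ by at most one, so $V_k>0$
with high probability along the sequence. Hence $\alpha(\Thr_k)\le\alpha$ for
large $k$. This completes part~(ii).

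\emph{Balanced predicates.} Fixing the coordinates in $J$ changes the mean of
$f$ by at most $\sum_{\emptyset\ne S\subset J}|\hat f(S)|$. If all influences
are at most $\tau_0$, each term is at most $\sqrt{\tau_0}$. Under a transitive
symmetry, the orbit of a nonempty $S$ covers $[k]$ and so has at least $k/|S|$
members. Parseval's identity then gives $|\hat f(S)|\le\sqrt{|S|/k}$. In both
cases $f$ is $(1/2,\tau)$-resilient for any prescribed $\tau$, once $\tau_0$
is small and $k_0$ is large.

By \cite[Theorem~1.1]{shmalo}, which completes \cite{ds,ns,huang}, the
capacity of the perceptron at $\kappa=0$ converges in probability to a
constant in $[0.833078599,\,0.833078600]$. Part~(i) now gives
$\alpha(f)\ge0.833$, and the first moment gives $\alpha(f)\le1$. At density
$0.8331$ the upper bound argument runs along the full sequence of $N$. This
proves Corollary~\ref{cor:balanced}.

\begin{remark}[Scope]
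The arity is arbitrary but fixed as $N\to\infty$, and the proof gives no
useful numerical value of $\tau$. It shows that solutions exist without giving
an algorithm to find them. We have not shown that weighted majorities are the
only predicates that approach the bound.
\end{remark}

\end{document}
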